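\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\providecommand{\Hom}{\textnormal{Hom}}
\providecommand{\Inf}{\textnormal{Inf}}
\providecommand{\Ind}{\textnormal{Ind}}
\providecommand{\Bott}{\textnormal{Bott}}
\providecommand{\wind}{\textnormal{wind}}
\providecommand{\Tr}{\textnormal{Tr}}
\providecommand{\Z}{\mathbb{Z}}
\providecommand{\C}{\mathbb{C}}
\providecommand{\R}{\mathbb{R}}
\providecommand{\Q}{\mathbb{Q}}
\providecommand{\T}{\mathbb{T}}
\providecommand{\cQ}{\mathcal{Q}}
\providecommand{\cF}{\mathcal{F}}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corl}{Corollary}
\newcommand{\introthmref}{pairs}
\newtheorem*{introthm}{Theorem \ref{\introthmref}}
\newtheorem*{introcorl}{Corollary \ref{\introthmref}}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
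\newtheorem{exam}{Example}
\newtheorem{remark}{Remark}

\title{Almost nilpotent pairs of unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that two unitary matrices which almost commute with their commutator are close, in operator norm and uniformly in the dimension, to two which do so exactly, provided that two winding numbers vanish. We then determine all finitely generated nilpotent groups for which $K$-theory gives the only obstruction to such perturbations. We also classify the matricially stable finitely generated virtually nilpotent groups, apart from one family of Hirsch length four. The classification is complete for virtually $2$-step nilpotent groups and for orientable almost flat manifolds. The fundamental group of such a manifold is matricially stable exactly when the manifold is a circle or a rational homology $3$-sphere with Nil geometry.
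\end{abstract}

\tableofcontents

\section{Introduction}

A finitely presented group is \emph{matricially stable}, or just \emph{stable}, if unitary matrices that almost satisfy its relations are close to unitary matrices that satisfy them exactly. Distances are taken in the operator norm, and the estimates must not depend on the size of the matrices. Voiculescu \cite{Voiculescu} showed that $\Z^2$ is not stable. The obstruction \cite{ExelLoring} is the integer
\[\wind(u,v)=\frac{1}{2\pi i}\Tr\log[u,v],\qquad [u,v]=uvu^{-1}v^{-1},\]
defined when $\|[u,v]-1\|<1$. Gong and Lin \cite{GongLin}, and Eilers, Loring and Pedersen \cite{ELP2}, proved that it is the only obstruction. We prove the corresponding statement for nilpotency class two.

\renewcommand{\introthmref}{pairs}
\begin{introthm}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $d\geq1$, let $u,v\in U(d)$, and put $z=[u,v]$. If
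\[\|[u,z]-1\|<\delta,\qquad \|[v,z]-1\|<\delta,\qquad \wind(u,z)=\wind(v,z)=0,\]
then there are $u',v'\in U(d)$, within $\varepsilon$ of $u,v$, that generate a nilpotent group of class at most $2$.
\end{introthm}

The condition on the winding numbers is necessary. Notice that $z$ need not be close to a scalar: its spectrum may be spread over the whole circle.

Following Willett \cite{Willett}, we call a group \emph{conditionally stable} if the perturbation is possible whenever the $K$-theoretic obstructions vanish (see Definition \ref{defcs}). We address the problem of deciding which virtually nilpotent groups are stable, and which are conditionally stable.

Eilers, Shulman and S{\o}rensen \cite{ESS} settled stability for crystallographic groups. The stable ones are the two line groups and the twelve wallpaper groups that contain a reflection or a glide reflection. They also showed that $\Z$ is the only stable non-trivial finitely generated torsion-free $2$-step nilpotent group. Dadarlat \cite{Dadarlat} removed the restriction on the class, by showing that rational cohomology in positive even degrees obstructs stability; see also \cite{Glebe}. In the positive direction, Willett \cite{Willett} proved for closed aspherical $3$-manifold groups that the perturbation is possible when the winding numbers vanish, but only after adding a representation of uncontrolled dimension. As he points out, this summand cannot be omitted for $\Z^3$. Lubotzky and Salomon \cite{LS} study perturbations that allow a small increase in dimension. In our results the dimension is never changed.

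Let $\Gamma$ be a finitely generated virtually nilpotent group, and let $N$ be a torsion-free nilpotent normal subgroup of finite index. Write $h$ for the Hirsch length of $N$ and $b$ for the dimension of $H_1(N;\Q)$. We call $\Gamma$ \emph{exceptional} if $h=4$, $b=2$, and some element of $\Gamma$ centralizes the center of $N$ while acting non-trivially on $H_1(N;\Q)$. None of this depends on $N$. Nilpotent groups and virtually $2$-step nilpotent groups are never exceptional.

\renewcommand{\introthmref}{conditional}
\begin{introthm}
Let $\Gamma$ be a finitely generated virtually nilpotent group that is not exceptional. Then $\Gamma$ is conditionally stable if and only if $b\leq2$ and $h\leq3$.
\end{introthm}

In particular, Theorem \ref{pairs} has no analogue for three matrices or for class three, even if all the $K$-theoretic obstructions are required to vanish.

\renewcommand{\introthmref}{stable}
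\begin{introthm}
Let $\Gamma$ be a finitely generated virtually nilpotent group that is not exceptional. Then $\Gamma$ is stable if and only if $b\leq 2$, $h\leq 3$, and the centralizer of every element $g$ of finite order satisfies $H_2(C_\Gamma(g);\Q)=0$.
\end{introthm}

We do not decide the exceptional case. It does not affect the following consequence.

\renewcommand{\introthmref}{almostflat}
\begin{introcorl}
Let $M$ be a closed connected orientable almost flat manifold of positive dimension. Then $\pi_1(M)$ is stable if and only if $M$ is a circle or a rational homology $3$-sphere with Nil geometry.
\end{introcorl}

Section \ref{sec:K} describes the obstructions. The $C^*$-algebra of the Heisenberg group is a field of rotation algebras, and in section \ref{sec:rotation} we show that an approximate representation of one fiber can always be corrected if the angle is allowed to move. In section \ref{sec:heisenberg} we cut an unobstructed approximate representation, at irrational angles, into pieces that each live near one fiber. Section \ref{sec:negative} contains the negative results, and the theorems above are deduced in section \ref{sec:final}.

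\section{$K$-theoretic obstructions}\label{sec:K}

All $C^*$-algebras used as domains are separable. We write $\cQ$ for any algebra of the form $\prod_nM_{d_n}/\bigoplus_nM_{d_n}$. An \emph{asymptotic representation} of $A$ is a $*$-homomorphism $\varphi\colon A\to\cQ$, unital if $A$ is unital. We denote by $\varphi_n\colon A\to M_{d_n}$ a set-theoretic representative. We say that $\varphi$ \emph{lifts} if the $\varphi_n$ can be chosen to be representations.

To show that $\varphi$ lifts, it is enough to show that every subsequence has a further subsequence that lifts. Since matrix units lift, lifting problems for $M_m(A)$ reduce to lifting problems for $A$. Taking ranks of lifted projections gives a homomorphism
\[\varphi_*\colon K_0(A)\to\textstyle\prod_n\Z/\bigoplus_n\Z,\]
whose target is torsion-free.

\begin{defi}\label{defcs}
Let $\Inf(A)\subset K_0(A)$ be the subgroup of classes killed by every finite-dimensional representation of $A$. An asymptotic representation $\varphi$ is \emph{unobstructed} if $\varphi_*$ vanishes on $\Inf(A)$. The algebra $A$ is \emph{stable} if all its asymptotic representations lift, and \emph{conditionally stable} if all the unobstructed ones do. We use the same words for a group $\Gamma$ when $A=C^*(\Gamma)$.
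\end{defi}

For finitely presented groups this agrees with the notion of stability in the introduction \cite[\S2]{ESS}. Every $*$-homomorphism $A\to B$ sends $\Inf(A)$ into $\Inf(B)$. We will use the following known results.

\begin{enumerate}
\item[(A)] Let $B$ be a unital non-commutative CW complex (NCCW complex) of dimension at most two. An asymptotic representation of $B$ lifts if it kills the image in $K_0(B)$ of the $K_0$-group of the ideal of open $2$-cells. One-dimensional NCCW complexes are semiprojective. See \cite{ELP}, in particular \S8.2. The classes coming from the $2$-cells lie in $\Inf(B)$, so $B$ is conditionally stable.

\item[(B)] Let $\Gamma$ be finitely generated and virtually nilpotent. It is amenable and residually finite, so $C^*(\Gamma)$ is residually finite-dimensional (RFD). This algebra satisfies the universal coefficient theorem (UCT) \cite{Tu}, and the assembly map $K_*^\Gamma(\underline{E}\Gamma)\to K_*(C^*(\Gamma))$ is an isomorphism \cite{HK}. As $\underline{E}\Gamma$ has a cocompact model, $K_0(C^*(\Gamma))$ is finitely generated. By \cite{BC,Lueck} its rank is
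\[\sum_{(g)}\sum_{k\geq0}\dim H_{2k}(C_\Gamma(g);\Q),\]
where $(g)$ runs through the conjugacy classes of elements of finite order.

\item[(C)] There is a natural homomorphism $\mu\colon H_2(\Gamma;\Z)\to K_0(C^*(\Gamma))$, which is rationally injective for the groups in (B). If $\alpha$ is represented by a relation $\prod_i[a_i,b_i]$, then, up to a universal sign, $\varphi_*(\mu\alpha)$ is the sequence $\frac1{2\pi i}\Tr\log\prod_i[\varphi_n(a_i),\varphi_n(b_i)]$, with the representatives chosen unitary \cite{Dadarlat2}. In particular, $\mu$ takes values in $\Inf(C^*(\Gamma))$.

\item[(D)] Let $W$ be a countable amenable group, $U$ a contractible compact metric space, and $\Omega$ a $2$-cocycle on $W$ with values in $C(U,\T)$. Then evaluation at any point of $U$ induces an isomorphism on the $K$-theory of the twisted crossed product $C(U)\rtimes_\Omega W$. This is proved in \cite[\S1]{ELPW}. It is stated there for an interval, and the proof uses only contractibility.
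\end{enumerate}

The next lemma is a form of the quasidiagonality argument of \cite{Dadarlat}.

\begin{lemma}\label{realize}
Let $A$ be a unital RFD algebra satisfying the UCT, and let $\kappa\colon K_0(A)\to\Z$ be a homomorphism with $\kappa[1]=0$. Then there is an asymptotic representation $\varphi$ such that, for every $x\in\Inf(A)$, $\varphi_*(x)$ is the constant sequence $\kappa(x)$.
\end{lemma}
\begin{proof}
Let $\pi$ be the direct sum of a separating sequence of finite-dimensional representations, each repeated infinitely often. Let $P_n$ be the projection onto the first $n$ summands. By the UCT and Paschke duality \cite[Chapter 5]{HigsonRoe}, there is a unitary $V$, commuting with $\pi(A)$ modulo compact operators, such that $\kappa[p]$ is the relative index of the projections $V\pi(p)V^*$ and $\pi(p)$. Since $V\pi(a)V^*-\pi(a)$ is compact, the maps $\varphi_n=P_nV\pi(\cdot)V^*P_n$ define an asymptotic representation. For large $n$ the relative index is the difference between the ranks determined by $\varphi_n(p)$ and $P_n\pi(p)$. Finally, the representations $P_n\pi$ kill $\Inf(A)$.
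\end{proof}

If $A$ has a character, the hypothesis $\kappa[1]=0$ can be dropped: subtract a multiple of that character from $\kappa$.

For the rest of this section $\Gamma$ is finitely generated and virtually nilpotent. A finite-dimensional representation $\sigma$ acts on $K_0(C^*(\Gamma))$ through $g\mapsto g\otimes\sigma(g)$.

\begin{lemma}\label{tensor}
Let $G$ be a finite quotient of $\Gamma$, with representation ring $R(G)$. If the character of $\xi\in R(G)\otimes\C$ vanishes on all elements of finite order of $\Gamma$, then $\xi$ acts as zero on $K_0(C^*(\Gamma))\otimes\C$.
\end{lemma}
\begin{proof}
Under the assembly map, the action corresponds to tensoring on equivariant $K$-homology. The element $\xi$ restricts to zero on finite subgroups, so it acts as zero on the complexified equivariant $K$-homology of each orbit of cells of $\underline E\Gamma$. By the skeletal filtration, some power $\xi^m$ acts as zero on $K_0^\Gamma(\underline E\Gamma)\otimes\C$. But $R(G)\otimes\C$ is a product of fields, so $\xi$ is a multiple of $\xi^m$.
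\end{proof}

\begin{prop}\label{rank}
The rank of $\Inf(C^*(\Gamma))$ is $\sum_{(g)}\sum_{k\geq1}\dim H_{2k}(C_\Gamma(g);\Q)$. The group $\Gamma$ is stable if and only if it is conditionally stable and this rank is zero.
\end{prop}
\begin{proof}
Let $r$ be the number of conjugacy classes of elements of finite order. By (B), the first claim says that the functionals $\pi_*$, for $\pi$ finite-dimensional, span a space of dimension $r$.

We recall why $\pi$ is a limit of representations with finite image. The closure of $\pi(\Gamma)$ has a torus $T$ as identity component, and equals $TE$ for a finite subgroup $E$. Write $\pi(s)=t_se_s$ for each generator $s$. With the $e_s$ fixed, the relations of $\Gamma$ say that a homomorphism between tori takes a prescribed torsion value at $(t_s)$. Torsion points are dense in the set of solutions, and they give representations with finite image.

Since $K_0$ is finitely generated, we may therefore consider only representations with finite image. The functional $\pi_*$ is the action of $\pi$ followed by the functional of the trivial representation. By Lemma \ref{tensor} it depends linearly on the values of the character of $\pi$ on the $r$ classes. Conversely, $\pi_*$ determines these values, through the spectral projections of elements of finite order. The $r$ classes remain distinct in some finite quotient \cite{Formanek}, so the span has dimension $r$.

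If $\Inf(C^*(\Gamma))$ is a torsion group, every asymptotic representation is unobstructed. If it is not, Lemma \ref{realize} gives an obstructed one, which cannot lift. This proves the second claim.
\end{proof}

The first part of the next lemma is the argument used for wallpaper groups in \cite{ESS}.

\begin{lemma}\label{wallpaper}\leavevmode
\begin{enumerate}
\item If $h\leq2$, then $\Gamma$ is conditionally stable.
\item If the wallpaper group $W$ contains an orientation-reversing element, then every twisted group algebra $C^*(W,c)$ is stable.
\end{enumerate}
\end{lemma}
\begin{proof}
If $h\leq 2$, then $N$ is free abelian. The algebra $C^*(\Gamma)$ consists of the $\Gamma/N$-invariant sections of the bundle of matrix algebras $\chi\mapsto\textnormal{End}(\Ind_N^\Gamma\chi)$ over the torus $\widehat N$. A sufficiently fine invariant triangulation of $\widehat N$ makes it an NCCW complex of dimension at most two, and (A) applies.

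In the second part $H_2(W;\Z)$ is finite, so the class of $c$ has finite order. Thus $C^*(W,c)$ is a direct summand of $C^*(G)$, where $G$ is a central extension of $W$ by a finite cyclic group. The centralizer in $G$ of an element of finite order is either $G$ or virtually cyclic, and $H_2(G;\Q)=0$. So $G$ is stable by the first part and Proposition \ref{rank}. Stability passes to direct summands.
\end{proof}

\section{Rotation algebras with a varying angle}\label{sec:rotation}

Fix $k\in\{1,2,3,4,6\}$ and a cyclic subgroup $\Z_k\subset SL(2,\Z)$. Let $\omega$ be the real $2$-cocycle on $\Z^2\rtimes\Z_k$ given by $\omega((m,g),(m',g'))=\frac12\det(m,gm')$. For a compact interval $I$ with coordinate $\theta$, put
\[R(I)=C(I)\rtimes_{\exp(2\pi i\theta\omega)}(\Z^2\rtimes\Z_k).\]
Its fiber at $\theta$ is $B_\theta=A_\theta\rtimes\Z_k$, where $A_\theta$ is the rotation algebra. Let $\tau_\theta$ be the canonical trace of $B_\theta$. By (D), we can identify $\Lambda=K_0(R(I))$ with the $K_0$-group of each fiber, and of $R(I')$ for each subinterval $I'$. We need two more known facts.

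\begin{enumerate}
\item[(E)] The group $\Lambda$ is free abelian of finite rank \cite{Elliott,ELPW}. For $k=1$ it has a basis $[1],\varrho$ with $\tau_\theta(\varrho)=\theta$ for all $\theta\in I$ \cite{Elliott}. The trace-preserving embedding $B_\theta\subset M_k(A_\theta)$, which is defined over all of $I$, then shows for every $k$ that $\theta\mapsto\tau_\theta(x)$ is affine for each $x\in\Lambda$.

\item[(F)] Call a finite direct sum of algebras $M_r$ and $M_r(C(\T))$ a \emph{circle algebra}. For irrational $\theta$, the algebra $B_\theta$ is simple, has a unique tracial state, and is the closure of an increasing union of unital circle subalgebras. This is \cite{ElliottEvans} for $k=1$. For $k>1$ the algebra is AF \cite{BK,ELPW}.
\end{enumerate}

Now let $\theta=p/q$ in lowest terms. Then $A_\theta$ is the algebra of sections of an $M_q$-bundle over $\T^2$, with irreducible representations $\pi_y$ for $y\in\T^2$. The group $\Z_k$ acts affinely on this torus, and freely outside a finite set. Let $\Sigma$ be the quotient of the free part, which is a connected surface. Over $\Sigma$ the algebra $B_\theta$ is an $M_{kq}$-bundle, whose fibers are given by the induced representations $\sigma_y=\Ind\,\pi_y$. Every irreducible representation of $B_\theta$ is a summand of $\sigma_y$ for some $y\in\T^2$. The $\sigma_y$ are all homotopic, and $(\sigma_y)_*=kq\,\tau_\theta$ on $\Lambda$.

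\begin{lemma}\label{bott}
Let $\theta=p/q$ be an interior point of $I$.
\begin{enumerate}
\item The group $\Inf(B_\theta)$ has a generator $\beta$ such that, for every open disc $O\subset\Sigma$, the Bott generator of the ideal $C_0(O)\otimes M_{kq}$ maps to $\pm\beta$.
\item There are finite-dimensional representations $\pi^+$ and $\pi^-$, of fibers arbitrarily close to $\theta$, with $\pi^\pm_*(\beta)=\pm1$.
\item The classes of finite-dimensional representations of $R(I)$ generate $\Hom(\Lambda,\Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A fine invariant triangulation of $\T^2$ makes $B_\theta$ an NCCW complex, with skeleta $B^0$ and $B^1$. By the six-term sequences, $K_0(B_\theta)\to K_0(B^1)$ is onto, with kernel generated by the Bott classes of the $2$-cells. Moreover $K_0(B^1)$ is the kernel of a homomorphism from $K_0(B^0)$ to a free abelian group, and so is a direct summand of $K_0(B^0)$. Since $B^0$ is finite-dimensional, there are two consequences. The Bott classes generate $\Inf(B_\theta)$, and every homomorphism $\Lambda\to\Z$ that kills them is an integer combination of classes of representations of $B_\theta$. As $\Sigma$ is connected, the Bott classes of all discs agree up to sign. This proves (1).

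There are fractions $\theta'=p'/q'$ arbitrarily close to $\theta$ with $qp'-pq'$ equal to either of $\pm1$. The generator of $\Z_k$ fixes a point in the spectrum of $A_{\theta'}$, because for $k>1$ its linear part does not have the eigenvalue $1$. Since $\Z_k$ is cyclic, the corresponding $q'$-dimensional representation extends to $B_{\theta'}$. Let $\beta'\in\Lambda$ be the image of $q\varrho-p[1]$. A $d$-dimensional representation of the fiber at $t$ takes the value $d(qt-p)$ on $\beta'$. So $\beta'\in\Inf(B_\theta)$, and the representations just constructed take the values $\pm1$ on it. Hence $\beta'=\pm\beta$, which proves (2).

For (3), subtract a multiple of $\pi^+_*$ from a given homomorphism so that it kills $\beta$, and use the first paragraph.
\end{proof}

The next lemma says that a large obstruction forces the presence of many approximate subrepresentations.

\begin{lemma}\label{contain}
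In the situation of Lemma \ref{bott}, let $\varphi$ be an asymptotic representation of $B_\theta$ with $\varphi_*(\beta)=(m_n)$. Let $\sigma$ be a finite-dimensional representation of $B_\theta$, let $\cF\subset B_\theta$ be finite, and let $\varepsilon>0$. For all large $n$ there is an isometry $V_n$ with
\[\|\varphi_n(a)V_n-V_n\sigma^{\oplus|m_n|}(a)\|<\varepsilon\qquad(a\in\cF).\]
\end{lemma}
\begin{proof}
We may enlarge $\sigma$ and then perturb it slightly. So we can assume that it is a direct sum of evaluations at distinct points of $\Sigma$. We treat each point $y$ inside its own small disc $O$. Taking these discs disjoint makes the resulting isometries have orthogonal ranges.

Trivialize the bundle over $O$, with matrix units $e_{jl}$. Choose compactly supported functions $f,g\colon O\to[0,1]$ with $gf=f$ and with $f=1$ on a smaller disc $O'$. Lift $\varphi(fe_{11})$ to a sequence of positive contractions. Their spectral projections $P_n$ for $[\frac12,1]$ define a projection $P\in\cQ$. It satisfies $\varphi(ge_{11})P=P$, and it acts as a unit on $\varphi(C_0(O')e_{11})$. The Bott class of $O'$ therefore maps to $[P']-[P]$ for some projection $P'\in M_2(P\cQ P)$. By Lemma \ref{bott}, $|m_n|\leq\textnormal{rank}\,P_n$ for large $n$. Replace $P_n$ by a subprojection of rank $|m_n|$.

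The elements $v_j=\varphi(ge_{j1})P$ satisfy $v_j^*v_l=\delta_{jl}P$. Over $O$, an element $a\in\cF$ is a matrix of functions $(a_{jl})$, and
\[\varphi(a)v_l=\sum_j\varphi(a_{jl}\,g\,e_{j1})P.\]
If $O$ is small enough, this is as close as we like to $\sum_ja_{jl}(y)v_j$. Lifting the $v_j$ gives the required isometries.
\end{proof}

\begin{prop}\label{local}
Let $\theta$ be an interior point of $I$. Every asymptotic representation of $B_\theta$ lifts when it is regarded as an asymptotic representation of $R(I)$.
\end{prop}
\begin{proof}
Let $\varphi\colon B_\theta\to\cQ$ be given.

\medskip
\noindent{\bf Case 1:} $\theta$ is rational.

Write $\varphi_*(\beta)=(m_n)$. After passing to a subsequence, and changing the sign of $\beta$ if necessary, we have $m_n\geq0$. Choose representations $\pi_j^\pm$ as in Lemma \ref{bott}, at angles tending to $\theta$. The sequence $\pi_j^+\oplus\pi_j^-$ defines an unobstructed asymptotic representation of $B_\theta$. By (A), it lifts to representations $\sigma_j$ of $B_\theta$.

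Apply Lemma \ref{contain} to each $\sigma_j$, with $\varepsilon=1/j$ and with increasing self-adjoint finite sets whose union is dense. If $j(n)\to\infty$ slowly enough, we obtain, up to unitary equivalence,
\[\varphi=\varphi'\oplus\big(\sigma_{j(n)}^{\oplus m_n}\big)_n
=\Big[\varphi'\oplus\big((\pi^-_{j(n)})^{\oplus m_n}\big)_n\Big]\oplus\big((\pi^+_{j(n)})^{\oplus m_n}\big)_n.\]
The second equality holds because the operator norm is not affected by multiplicities. Every summand is an asymptotic representation of $B_\theta$. The last one already consists of representations of $R(I)$, and it takes the value $(m_n)$ on $\beta$. So the part in square brackets is unobstructed, and it lifts by (A).

\medskip
\noindent{\bf Case 2:} $\theta$ is irrational.

Represent $\varphi_*$ by a sequence $\kappa_n\in\Lambda^*=\Hom(\Lambda,\Z)$. By (F), we have $d_n\to\infty$ and $\kappa_n/d_n\to\tau_\theta$ in $\Lambda^*\otimes\R$. Let $I'\subset I$ be an interval with $\theta$ in its interior, and let $S\subset\Lambda^*$ be the semigroup of classes of finite-dimensional representations of $R(I')$. We claim that $\kappa_n\in S$ for large $n$.

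First we show that $\tau_\theta$ lies in the interior of the cone spanned by $S$. If not, there is a non-zero $x\in\Lambda\otimes\R$ which is non-negative on $S$ and has $\tau_\theta(x)\leq0$. The affine function $t\mapsto\tau_t(x)$ is non-negative at the rational points of $I'$, so it vanishes identically. Thus $x$ vanishes on all the representations $\sigma_y$ of all rational fibers. By non-negativity it vanishes on their irreducible summands, and hence on $S$. This contradicts Lemma \ref{bott}(3).

We can therefore choose $s_1,\ldots,s_r\in S$ that generate $\Lambda^*$ and span a cone $C$ with $\tau_\theta$ in its interior. Only finitely many points of $\Lambda^*$ have the form $\sum t_is_i$ with $0\leq t_i\leq1$. Some $s_0\in S$ translates all of them into $S$, and then $s_0+(C\cap\Lambda^*)\subset S$. Since $\kappa_n-s_0\in C$ for large $n$, the claim follows.

Letting $I'$ shrink slowly to $\theta$, we get representations $\pi_n$ of $R(I)$, of class $\kappa_n$ and dimension $d_n$, which define an asymptotic representation $\psi$ of $B_\theta$ with $\psi_*=\varphi_*$. It remains to see that $\varphi$ and $\psi$ are unitarily equivalent. This is the usual uniqueness argument for circle algebras.

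Let $D\subset B_\theta$ be a circle subalgebra as in (F), and lift $\varphi|_D$ and $\psi|_D$. On each summand of $D$, the two lifts eventually have the same dimension. On a summand $M_r(C(\T))$ each lift is determined, up to equivalence, by the eigenvalues of one unitary. The two sequences of eigenvalue distributions converge to the same probability measure, since the trace of $B_\theta$ is unique. This measure has full support, since the trace is faithful. So, if we list the eigenvalues in cyclic order starting from a point that is not an atom, the largest distance between corresponding eigenvalues tends to zero. Hence $\varphi|_D$ and $\psi|_D$ are unitarily equivalent in $\cQ$. A diagonal argument over $D$ finishes the proof.
\end{proof}

\begin{remark}
Hua and Lin \cite{HuaLin} studied perturbations of the rotation relation with the angle held fixed, under a trace condition. In Proposition \ref{local} there is no condition, because the obstruction is carried away by exact representations at nearby angles. For $k=1$ and $\theta=0$, these can be taken to be Voiculescu's matrices.
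\end{remark}

\section{Virtually Heisenberg groups}\label{sec:heisenberg}

In this section $\Gamma$ has $b=2$ and $h=3$, and $A=C^*(\Gamma)$. If $C(X)$ is a unital central subalgebra of $A$, we write $A_J$ for the restriction of $A$ to a closed set $J\subset X$, and $A_x$ for the fiber at a point $x$.

\begin{lemma}\label{structure}
There is a compact $1$-manifold $X$, possibly with boundary, and a unital central embedding $C(X)\subset A$ with the following properties.
\begin{enumerate}
\item Every interior point has a closed neighborhood $J$ such that $A_J\cong M_m(R(I))$ for some $m$, $k$ and $I$, compatibly with a homeomorphism $J\cong I$.
\item The fiber at every boundary point is stable.
\end{enumerate}
\end{lemma}
\begin{proof}
This is an application of Mackey's method. Let $Z\cong\Z$ be the center of $N$, and let $\Delta\subset\Gamma$ be the preimage of the maximal finite normal subgroup of $\Gamma/Z$. Then $W=\Gamma/\Delta$ is a wallpaper group, and $\Gamma$ acts on $Z$ by the orientation character $\epsilon$ of $W$. In particular $Z$ is central of finite index in $\Delta$. So there is a surjection $\ell\colon\Delta\to\Z$ with finite kernel, and $\ell(gag^{-1})=\epsilon(g)\ell(a)$.

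The algebra $C^*(\Delta)$ is a finite direct sum of matrix algebras over $C(\T)$. Near a point $\rho$, its spectrum $\widehat\Delta$ is parametrized by $\rho_t=e^{2\pi it\ell}\rho$. The group $\Gamma$ acts on $\widehat\Delta$ through the finite group $\textnormal{Aut}(\Delta)$, and the stabilizer $\Gamma_\rho$ acts near $\rho$ by $t\mapsto\epsilon(g)t$. Put $X=\widehat\Delta/\Gamma$. The point $\rho$ maps to the boundary exactly when $\epsilon$ is non-trivial on $\Gamma_\rho$. Write $W_\rho=\Gamma_\rho/\Delta$.

Suppose that $\rho$ maps to an interior point. Let $J$ be a short closed arc $\{\rho_t\}$ around $\rho$, which we identify with its image in $X$. Its distinct translates are disjoint, so $A_J$ is a matrix algebra over $C^*(\Gamma_\rho)_J$. The latter contains $C^*(\Delta)_J=C(J,M_r)$, where $r=\dim\rho$. For $g\in\Gamma_\rho$ choose unitaries $U_g\in M_r$ and integers $\ell(g)$, extending $\rho$ and $\ell$, such that
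\[U_g\rho(a)U_g^*=\rho(gag^{-1}),\qquad U_{ag}=\rho(a)U_g,\qquad \ell(ag)=\ell(a)+\ell(g)\qquad(a\in\Delta).\]
The elements $T_g=g\,(e^{2\pi it\ell(g)}U_g)^*$ commute with $C(J,M_r)$ and depend only on the image of $g$ in $W_\rho$. They satisfy $T_gT_{g'}=c_t(g,g')T_{gg'}$, where
\[c_t=c_0\,e^{2\pi it\nu},\qquad \nu(g,g')=\ell(gg')-\ell(g)-\ell(g').\]
By the universal properties, $C^*(\Gamma_\rho)_J\cong M_r(C(J)\rtimes_cW_\rho)$.

Since $W_\rho$ preserves orientation, it has the form $\Z^2\rtimes\Z_k$, and $H_2(W_\rho;\Z)\cong\Z$. Hence $c_0$ is cohomologous to $e^{2\pi i\theta_0\omega}$ for some $\theta_0$, and $\nu$ is cohomologous over $\R$ to $\lambda\omega$ for some $\lambda$. Up to sign, $\nu$ is the class of the central extension $\Gamma_\rho/\ker\ell\to W_\rho$. This extension is not virtually abelian, so $\lambda\neq0$. Thus $c_t$ is cohomologous to $e^{2\pi i(\theta_0+\lambda t)\omega}$, continuously in $t$. This proves (1).

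At a boundary point, the same computation with $t=0$ shows that the fiber is a matrix algebra over $C^*(W_\rho,c_0)$. It is stable by Lemma \ref{wallpaper}.
\end{proof}

Call an interior point of $X$ \emph{irrational} if it corresponds to an irrational angle in Lemma \ref{structure}(1). These points are dense. The following lemma is the only place where we use the vanishing of the obstructions for $A$.

\begin{lemma}\label{cut}
Let $\varphi\colon A\to\cQ$ be unobstructed. Let $x_1,\ldots,x_s$ be irrational points that cut $X$ into closed arcs $Y_1,\ldots,Y_r$. For every finite set $\cF\subset A$ and every $\delta>0$, there are orthogonal projections $P_1,\ldots,P_r\in\cQ$ with sum $1$ such that
\begin{enumerate}
\item $P_j$ commutes with $\varphi(C(X))$, and $\varphi(f)P_j=0$ whenever $f\in C(X)$ vanishes on $Y_j$;
\item $\|P_j\varphi(a)-\varphi(a)P_j\|<\delta$ for all $a\in\cF$.
\end{enumerate}
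\end{lemma}
\begin{proof}
Fix $i$. By (F), there is a circle algebra $D\subset A_{x_i}$ that contains, for each $a\in\cF$, an element $a'$ within $\delta/8$ of the image of $a$. Since $D$ is semiprojective, its inclusion lifts to a homomorphism $\iota\colon D\to A_{\overline J}$, for a small open arc $J=J_i$ around $x_i$. After shrinking $J$ we have $\|a|_{\overline J}-\iota(a')\|<\delta/8$ for all $a\in\cF$. We also take the arcs $J_i$ to be disjoint.

The formula $f\otimes d\mapsto f\iota(d)$ defines a homomorphism $C_0(J)\otimes D\to A$, and its composite with $\varphi$ is unobstructed. The unitization of $C_0(J)\otimes D$ is an NCCW complex of dimension at most two, so the composite lifts by (A). A finite-dimensional representation of $C_0(J)\otimes D$ extends canonically to bounded Borel functions on $J$ tensored with $D$. In this way we get a homomorphism $\psi_i$ from this larger algebra to $\cQ$, which extends the composite.

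Regard $\mathcal B=\bigoplus_jC(Y_j)$ as the algebra of functions on $X$ that are continuous except for jumps at the $x_i$, where we take them to be continuous from the right. Choose $g_i\in\mathcal B$, with values in $[0,1]$ and compact support in $J_i$, that jumps by $1$ at $x_i$. As a vector space, $\mathcal B=C(X)\oplus\bigoplus_i\C g_i$. Extend $\varphi|_{C(X)}$ linearly to a map $\Phi\colon\mathcal B\to\cQ$ by
\[\Phi(g_i)=G_i:=\psi_i(g_i\otimes1).\]
Then $\Phi$ agrees with $\psi_i(\cdot\otimes1)$ on the functions with compact support in $J_i$.

Choose a continuous $f_i\colon X\to[0,1]$, with compact support in $J_i$, such that $f_ig_i=g_i$. Then $G_i=\varphi(f_i)G_i=G_i\varphi(f_i)$. It follows that $G_iG_{i'}=0$ for $i\neq i'$, and that $\varphi(f)G_i=\varphi(ff_i)G_i=\Phi(fg_i)$ for $f\in C(X)$. So $\Phi$ is a $*$-homomorphism. The projections $P_j=\Phi(1_{Y_j})$ satisfy (1).

For $a\in\cF$ we have
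\[\varphi(a)G_i-G_i\varphi(a)=\varphi(af_i)G_i-G_i\varphi(af_i).\]
The element $\varphi(af_i)$ is within $\delta/8$ of $\psi_i(f_i\otimes a')$, which commutes with $G_i$. So this commutator has norm at most $\delta/4$. Each $P_j$ is the sum of an element of $\varphi(C(X))$ and at most two terms $\pm G_i$, which gives (2).
\end{proof}

\begin{prop}\label{heisenberg}
If $b=2$ and $h=3$, then $\Gamma$ is conditionally stable.
\end{prop}
\begin{proof}
Let $\varphi$ be unobstructed. Apply Lemma \ref{cut} to a sequence of subdivisions of $X$ with mesh tending to zero, with increasing finite sets $\cF$ whose union is dense, and with $r\delta\to0$. Lift the projections and pass to a diagonal sequence. For each $n$ we obtain non-zero orthogonal projections $P_{n,j}\in M_{d_n}$ with sum $1$, and points $y_{n,j}\in X$, such that
\[\Big\|\varphi_n(a)-\sum_jP_{n,j}\varphi_n(a)P_{n,j}\Big\|\to0,\qquad \max_j\big\|(\varphi_n(f)-f(y_{n,j}))P_{n,j}\big\|\to0\]
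for all $a\in A$ and $f\in C(X)$.

Let $\varepsilon_{n,j}$ be the distance, measured on a fixed finite generating set of $\Gamma$, from the block $P_{n,j}\varphi_nP_{n,j}$ to the representations of $\Gamma$ on the range of $P_{n,j}$. It is enough to show that $\max_j\varepsilon_{n,j}\to0$. Suppose not. Along a subsequence we can choose $j(n)$ such that $\varepsilon_{n,j(n)}$ stays away from zero and $y_{n,j(n)}$ converges to a point $x$. These blocks define an asymptotic representation of $A$ that factors through $A_x$. It lifts, by Lemma \ref{structure} and Proposition \ref{local}. This is a contradiction.
\end{proof}

\section{Groups that are not conditionally stable}\label{sec:negative}

The negative results rest on a rigidity property of exact representations of nilpotent groups. Its proof uses the fact that a scalar commutator permutes eigenvalues; compare \cite[Lemma 3 and Proposition 1]{AV}, where this is used to find the nilpotent subgroups of $SU(2)$.

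\begin{lemma}\label{central}
Let $N$ be a finitely generated nilpotent group, and let the representations $\pi_n$ lift an asymptotic representation $\Phi$ of $N$. Suppose that $\Phi(g)$ commutes with $\Phi(N)$ and that its spectrum is not all of $\T$. Then $\pi_n(g)$ commutes with $\pi_n(N)$ for large $n$.
\end{lemma}
\begin{proof}
For large $n$ the spectrum of $\pi_n(g)$ misses a fixed arc. Consider the iterated commutators $[\cdots[g,s_1],\ldots,s_k]$, with the $s_i$ in a finite generating set. They are trivial for large $k$. Those with $k\geq1$ are sent by $\pi_n$ to within $\delta_n$ of $1$, where $\delta_n\to0$.

Suppose that $g$ is not scalar in some irreducible summand $\pi$ of $\pi_n$. Choose an iterated commutator $c$ with $\pi(c)$ not scalar and $k\geq0$ maximal. By Schur's lemma there is a generator $s$ for which the scalar $\lambda=\pi([c,s])$ is not $1$. The spectrum of $\pi(c)$ is invariant under multiplication by $\lambda$, and $|\lambda-1|\leq\delta_n$. So it meets every arc of length $2\delta_n$. For large $n$ this is impossible, both when $k=0$ and when $k\geq1$.
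\end{proof}

Suppose that $g_1,\ldots,g_m$ all satisfy the hypotheses of the lemma. Each open and closed part of the joint spectrum of the $\Phi(g_i)$ determines a summand of $\Phi$. By the lemma, this summand is lifted by subrepresentations of the $\pi_n$. We use this to separate obstructions that cancel in $K_0(C^*(\Gamma))$.

\begin{prop}\label{negative}
Let $\Gamma$ be a finitely generated virtually nilpotent group that is not exceptional. If $b\geq3$ or $h\geq4$, then $\Gamma$ is not conditionally stable.
\end{prop}
\begin{proof}
Put $V=H_1(N;\Q)$. Let $F$ be the finite image of $\Gamma$ in $GL(V)$, and let $\Gamma_1$ be the kernel of $\Gamma\to F$. For an asymptotic representation $\varphi$ of $N$, write $\varphi^\gamma(g)=\varphi(\gamma g\gamma^{-1})$ and
\[\Phi=\bigoplus_{\gamma\in\Gamma/N}\varphi^\gamma,\qquad \Phi_1=\bigoplus_{\gamma\in\Gamma_1/N}\varphi^\gamma.\]
Assume that $\Gamma$ is conditionally stable. Induction is given by a homomorphism $C^*(\Gamma)\to M_{[\Gamma:N]}(C^*(N))$. So if $\varphi$ is unobstructed, then $\Ind\,\varphi$ is unobstructed, and its restriction $\Phi$ to $N$ has a lift $(\pi_n)$. We will choose $\varphi$ so that this is absurd.

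Let $N_j$ be the group of elements having a positive power in the $j$-th term of the descending central series of $N$, and put $L_j=N_j/N_{j+1}$. If $b=2$ and $h\geq4$, then $L_2\otimes\Q=\bigwedge^2V$, and $L_3\otimes\Q$ is a non-zero quotient of $V\otimes\bigwedge^2V$. So there are three cases.

\medskip
\noindent{\bf Case 1:} $b\geq3$.

Here we use the obstruction carried by a $2$-sphere, as in the classical examples of almost commuting triples \cite{Davidson}. The group $F$ acts faithfully on the torus $\widehat{L_1}$. Choose a small closed ball $U$ in it whose translates are disjoint, and a round $2$-sphere $S\subset U$. By Lemma \ref{realize} there is an asymptotic representation $\varphi$ of $C(S)$ that is non-zero on the Bott class. As an asymptotic representation of $N$ it is unobstructed, because it factors through $C(U)$.

If $U$ is small enough, Lemma \ref{central} applies to every generator of $N$. So for large $n$, $\pi_n$ is a sum of characters close to the translates of $S$. Those close to $S$ lift $\Phi_1$, which is a multiple of $\varphi$. Retracting them onto $S$ lifts this multiple to representations of $C(S)$. This contradicts the choice of $\varphi$.

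\medskip
\noindent{\bf Case 2:} $b=2$ and $L_3$ has rank two.

The group $L_3$ is central in $G=N/N_4$, and $F$ acts faithfully on $L_3\otimes\Q=V\otimes\bigwedge^2V$. Choose a small closed disc $U\subset\widehat{L_3}$ whose translates are disjoint, a closed annulus $Y\subset U$, and a homotopy equivalence $\zeta\colon Y\to\T$. Let $B_U$ and $B_Y$ be the restrictions of $C^*(G)$ to $U$ and $Y$.

The algebra $B_Y$ is a twisted crossed product of $C(Y)$ by the poly-$\Z$ group $G/L_3$, so it satisfies the UCT. It is a continuous field over $Y$ \cite{Rieffel}. Its fiber at a character $\chi$ of finite order is a direct summand of $C^*(G/\ker\chi)$, and these characters are dense, so $B_Y$ is RFD. By (D), the multiplication map $C(Y)\otimes B_U\to B_Y$ is an isomorphism on $K$-theory over each half of the annulus, and over their intersection. The Mayer--Vietoris sequence gives
\[K_0(B_Y)\cong K_0(B_U)\oplus K_1(B_U).\]
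For $g\in G$, the class $[g]\in K_1(B_U)$ corresponds to the Bott class $\Bott(\zeta,g)\in\Inf(B_Y)$ of the commuting unitaries $\zeta$ and $g$.

Choose $x\in N$ and a homomorphism $f\colon G\to\Z$ with $f(x)\neq0$. Twisting a finite-dimensional representation of $B_U$ by the characters $e^{2\pi itf}$ gives a homomorphism $B_U\to M_d(C(\T))$, and hence a homomorphism $\kappa\colon K_1(B_U)\to\Z$ with $\kappa[g]=d\,f(g)$. Extend $\kappa$ by zero on $K_0(B_U)$, and let $\varphi$ be the asymptotic representation of $B_Y$ given by Lemma \ref{realize}. It is unobstructed on $N$, since $C^*(N)\to B_Y$ factors through $B_U$.

Let $w_1,w_2\in N_3$ map to a basis of $L_3$. If $U$ is small enough, Lemma \ref{central} applies to them. So $\Phi_1$ is lifted by representations in which $w_1,w_2$ are central and have joint spectrum close to $Y$. Extend $\zeta$ to a neighborhood of $Y$. In these representations $\zeta(w_1,w_2)$ commutes with $x$, so $\Phi_1$ kills $\Bott(\zeta,x)$. But its value on this class is
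\[\sum_{\gamma\in\Gamma_1/N}\kappa[\gamma x\gamma^{-1}]=[\Gamma_1:N]\,d\,f(x)\neq0.\]

\medskip
\noindent{\bf Case 3:} $b=2$ and $L_3$ has rank one.

Work first in the graded Lie algebra $\bigoplus_j L_j\otimes\Q$. The elements of $V$ that commute with $L_2$ form an $F$-invariant line $\Q y$. Choose an invariant complement $\Q x$, and let $\chi,\chi'\colon F\to\{\pm1\}$ be the characters of $\Q x$ and $\Q y$. Put $z=[x,y]$. Then $L_3\otimes\Q$ is spanned by $[x,z]$ and has character $\chi'$. The Jacobi identity gives $[y,[x,z]]=0$. So either $L_4=0$ and $h=4$, or $L_4$ has rank one and character $\chi\chi'$.

Let $w\in N_3$ and $v\in N_4$ map to generators of $L_3$ and $L_4$, omitting $v$ if $L_4=0$. Modulo $N_5$, an element of $\Gamma$ acts by $w\mapsto w^{\chi'}v^m$ and $v\mapsto v^{\chi\chi'}$, for some integer $m$. So $M=\langle w^3,v\rangle N_5$ is normal in $\Gamma$. Let $\eta$ be the character of $M/N_5$ that sends $w^3$ and $v$ to $e^{2\pi i/3}$. Its stabilizer in $\Gamma$ is exactly $\Gamma_1$. This is clear if $L_4\neq0$. If $L_4=0$, then $N_3$ is the center of $N$, and it is the hypothesis that $\Gamma$ is not exceptional. Since $N/\ker\eta$ is residually finite, there is a representation $\sigma$ of $N$ with finite image in which $M$ acts by the scalars $\eta$. Let $d$ be its dimension.

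Put $H=N/N_3$. The space $H_2(H;\Q)\cong V\otimes\bigwedge^2V$ has dimension two, and $\Gamma_1$ acts trivially on it. The exact sequence
\[H_2(N;\Q)\to H_2(H;\Q)\to L_3\otimes\Q\]
gives a class $\alpha\in H_2(N;\Z)$ whose image $\bar\alpha\in H_2(H;\Z)$ has infinite order. By (C) there is $\kappa\colon K_0(C^*(H))\to\Z$ with $\kappa(\mu\bar\alpha)\neq0$. Let $\psi_+$ and $\psi_-$ be asymptotic representations of $H$ that realize $\kappa$ and $-\kappa$ as in Lemma \ref{realize}, and put
\[\varphi=(\psi_+\otimes\sigma)\oplus\psi_-^{\oplus d}.\]
As $N$ is torsion-free, Lemma \ref{tensor} shows that $\sigma$ acts on $K_0(C^*(N))\otimes\Q$ as multiplication by $d$. So $\varphi$ is unobstructed.

By Lemma \ref{central}, applied to $w^3$ and $v$, the summand of $\Phi$ on which $M$ acts by $\eta$ lifts. This summand is $\bigoplus_{\gamma\in\Gamma_1/N}(\psi_+\otimes\sigma)^\gamma$. Its value on $\mu\alpha\in\Inf(C^*(N))$ is $[\Gamma_1:N]\,d\,\kappa(\mu\bar\alpha)\neq0$, a contradiction.
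\end{proof}

\section{Nilpotent pairs and stable groups}\label{sec:final}

\begin{theorem}\label{pairs}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $d\geq1$, let $u,v\in U(d)$, and put $z=[u,v]$. If $\|[u,z]-1\|<\delta$, $\|[v,z]-1\|<\delta$ and $\wind(u,z)=\wind(v,z)=0$, then there are $u',v'\in U(d)$, within $\varepsilon$ of $u,v$, that generate a nilpotent group of class at most $2$.
\end{theorem}
\begin{proof}
Suppose this fails for some $\varepsilon$. A sequence of counterexamples with $\delta\to0$ defines an asymptotic representation $\varphi$ of the Heisenberg group
\[H=\langle x,y\mid [x,[x,y]],\ [y,[x,y]]\rangle\]
that does not lift. The two relators represent a basis of $H_2(H;\Q)$. By Proposition \ref{rank} and (C), their images under $\mu$ span $\Inf(C^*(H))\otimes\Q$, and the values of $\varphi_*$ on them are the two winding numbers. So $\varphi$ is unobstructed, contrary to Proposition \ref{heisenberg}.
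\end{proof}

\begin{theorem}\label{conditional}
Let $\Gamma$ be a finitely generated virtually nilpotent group that is not exceptional. Then $\Gamma$ is conditionally stable if and only if $b\leq2$ and $h\leq3$.
\end{theorem}
\begin{proof}
Combine Lemma \ref{wallpaper} with Propositions \ref{heisenberg} and \ref{negative}.
\end{proof}

\begin{exam}
The free nilpotent group of rank $r\geq2$ and class $c\geq 1$ is conditionally stable if and only if $r=2$ and $c\leq2$. The fundamental group of every closed $3$-manifold with Nil geometry is conditionally stable. By Proposition \ref{rank} and (C), its obstructions are exactly the winding numbers of the classes in $H_2$. So for these manifolds the auxiliary representation in Willett's theorem \cite{Willett} is not needed.
\end{exam}

\begin{theorem}\label{stable}
Let $\Gamma$ be a finitely generated virtually nilpotent group that is not exceptional. Then $\Gamma$ is stable if and only if $b\leq 2$, $h\leq 3$, and the centralizer of every element $g$ of finite order satisfies $H_2(C_\Gamma(g);\Q)=0$.
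\end{theorem}
\begin{proof}
When $h\leq3$, no subgroup of $\Gamma$ has rational homology above degree three. Now apply Theorem \ref{conditional} and Proposition \ref{rank}.
\end{proof}

\begin{corl}\label{almostflat}
Let $M$ be a closed connected orientable almost flat manifold of positive dimension. Then $\pi_1(M)$ is stable if and only if $M$ is a circle or a rational homology $3$-sphere with Nil geometry.
\end{corl}
\begin{proof}
The manifold $M$ is an infranilmanifold. So it is aspherical, and its fundamental group is torsion-free and virtually nilpotent with $h=\dim M$. If $h$ is even, the fundamental class rules out stability, by Proposition \ref{rank}. If $h$ is odd, the group is not exceptional. By Theorem \ref{stable} it is then stable exactly when $h=1$, or when $h=3$, $b=2$ and $H_2(M;\Q)=0$. The second alternative says that $M$ has Nil geometry and, by Poincar\'e duality, is a rational homology sphere.
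\end{proof}

\begin{exam}
The group $\langle s,t\mid s^3=t^3=(st)^3\rangle$ is the fundamental group of a Seifert fibered space over $S^2(3,3,3)$ with non-zero Euler number and first homology $(\Z/3)^2$. It is therefore stable. By \cite{ESS}, neither its nilpotent subgroups of finite index nor its quotient by the center, the wallpaper group $p3$, is stable.
\end{exam}

\begin{remark}
For an exceptional group, Proposition \ref{rank} still gives a necessary condition for stability. The argument in Case 3 of Proposition \ref{negative} does not apply, because the stabilizer of $\eta$ then contains elements that reverse the sign of $\bar\alpha$. We leave open which exceptional groups are stable or conditionally stable.
\end{remark}

\end{document}
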